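\documentclass{amsart}
\usepackage{amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\def\bk{\Bbbk}\def\bZ{\mathbb Z}\def\bA{\mathbb A}\def\bO{\mathbb O}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cB{\mathcal B}
\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cT{\mathcal T}
\def\sA{\mathsf A}\def\sB{\mathsf B}\def\sF{\mathsf F}\def\sH{\mathsf H}
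\def\sK{\mathsf K}\def\sN{\mathsf N}\def\sP{\mathsf P}\def\sS{\mathsf S}
\def\fg{\mathfrak g}\def\fp{\mathfrak p}\def\fn{\mathfrak n}
\def\fm{\mathfrak m}\def\fu{\mathfrak u}
\def\rr{\mathbf r}\def\one{\mathbf 1}\def\bun{\mathrm{vec}}
\def\al{\alpha}\def\la{\lambda}\def\te{\theta}\def\vt{\vartheta}
\def\ta{\tau}\def\Om{\Omega}\def\eps{\epsilon}
\def\ang#1{\langle#1\rangle}

\begin{document}
\title{Counting Higgs bundles on singular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Mozgovoy--Schiffmann count of semistable twisted Higgs bundles to reduced projective curves with arbitrary singularities over a finite field, for vector bundles and for torsion-free sheaves of any rank and degree. For nodal curves we obtain a closed formula in Macdonald polynomials, which shows that the coprime count is independent of the degree. We prove that this independence fails for general singularities.
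\end{abstract}
\maketitle

\section{Introduction}
In this paper we count semistable twisted Higgs bundles on singular curves over a finite field $\bk=\mathbb F_q$.
For a smooth curve of genus $g$, Schiffmann \cite{S} counted the usual Higgs bundles of coprime rank and degree, and Mozgovoy and Schiffmann \cite{MS} treated all ranks and degrees, for the canonical twist and for twists of degree $>2g-2$.
Mellit \cite{M1} and Mozgovoy and O'Gorman \cite{MO} reduced these formulas to the ones predicted by Hausel, Rodriguez-Villegas and Mozgovoy, and so proved the conjecture stated in \cite{MS}.
Parabolic and irregular versions are in \cite{M2,FSS}.
In all these works the curve is smooth. Higgs sheaves on nodal curves have been studied geometrically \cite{BBN,Bh}, but we know of no count in general rank.

The method of \cite{MS} integrates the Harder--Narasimhan recursion into a quantum torus.
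On a singular curve this fails, since the volume of extensions of two Higgs sheaves depends on their stalks and Higgs fields at the singular points.
We replace the quantum torus by a quotient of a Hall algebra attached to the singularities.

Let $X$ be a connected reduced projective curve over $\bk$ with geometrically irreducible components.
Let $\nu:C=\bigsqcup_cC_c\to X$ be its normalization, $g_c$ the genus of $C_c$, and $L$ a line bundle on $X$ of degree $l_c$ on $C_c$.
A \emph{Higgs sheaf} is a torsion-free sheaf $E$ with a map $\te:E\to E\otimes L$.
Its \emph{class} is $(\rr,d)$, where $\rr=(r_c)$ lists the ranks on the components and $d=\chi(E)$.
Fix positive integers $h=(h_c)$ and define semistability by the slope $d/(h\cdot\rr)$.
Let $w(E)$ be any function of the isomorphism classes of the completed stalks of $E$ at the singular points.
We compute
\[\sH_w(\rr,d)=q^{-\frac12\sum l_cr_c^2}\sum_{(E,\te)}\frac{w(E)}{|\Aut(E,\te)|},\]
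the sum being over semistable Higgs sheaves of class $(\rr,d)$.
The weight $w=1$ counts all of them; the indicator function $w=\bun$ of locally free sheaves counts Higgs bundles.
After tensoring with a line bundle of multidegree proportional to $h$, we may assume
\begin{equation}\label{large}
\ta:=d/(h\cdot\rr)\ \ge\ 1+\max_c r_c|l_c|.
\end{equation}

Fix a line bundle $N\supset\omega_X$ which equals $\omega_X$ on the smooth locus. For Gorenstein $X$ take $N=\omega_X$.
We assume throughout that
\[e_c:=l_c-\deg N|_{C_c}\ge0\qquad\text{for all }c.\]
For an integral Gorenstein curve this is the condition $\deg L\ge2g-2$ of \cite{MS}, with $g$ the arithmetic genus.

The formula has a local ingredient and a global one.
Write $\nu^*N=K_C(Z)$ and put $R=\cO_C/\cO_C(-Z)\supset A=\cO_X/\cO_C(-Z)$. These are finite rings.
Choose a generator $\varpi$ of $N$ near the singular points, and let $\res:R\to\bk$ send $f$ to the sum of the (traced) residues of $f\varpi$ along $Z$.
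Given rank vectors $\rr_1,\dots,\rr_k$, let $M_i$ be the projective $R$-module of rank $\rr_i$, and filter $M=\bigoplus M_i$ by $M^i=M_1\oplus\dots\oplus M_i$.
Equip $\fg=\End_RM$ with the form $\ang{\Phi,\te}=\res\Tr(\Phi\te)$.
For an $A$-submodule $V\subset M$, let $V_i\subset M_i$ be its graded pieces and let $\fp_V\subset\fg$ consist of the maps preserving $V$ and the flag.
If $RV=M$, then $V$ describes the singular stalks of a torsion-free sheaf (\S\ref{normal}), so $w(V)$ is defined. Otherwise put $w(V)=0$.
Define a class function of $\Phi=(\Phi_i)\in\prod\End_RM_i$ by
\begin{equation}\label{Lambda}
\Lambda_w(\Phi)=|\fg|^{-1/2}\sum_{V:\ \Phi\perp\fp_V}w(V)\,|\fp_V|\prod_{i=1}^kz_i^{-\dim_\bk M_i/V_i}.
\end{equation}

For a partition $\la$ put $n(\la)=\sum(i-1)\la_i$ and $\ang{\la,\la}=\sum(\la'_i)^2$.
Let $\fu_\la$ be the space of strictly lower block triangular matrices with diagonal blocks of sizes $\la'_1,\la'_2,\dots$, and let $U_i$ be the block $(i+1,i)$ of $U\in\fu_\la$.
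For $b\in Z$ and a class function $f$ set
\[\int f\,d\mu_{\la,b}=\frac{\int_{\fu_\la(\hat\cO_b)}f(U)z^{\delta(U)}dU}{\int_{\fu_\la(\hat\cO_b)}z^{\delta(U)}dU},\qquad
\delta(U)=\sum_{i\ge1}\dim_\bk\operatorname{coker}(U_i\cdots U_1),\]
where $dU$ is a Haar measure.
Let $\sS^c_\la(z)=q^{(g_c-1)\ang{\la,\la}}J_\la(z)H_\la(z)$ be Schiffmann's rational function for $C_c$, given in \cite[\S1]{MS} in terms of the zeta function and expanded at $z=0$.
Define the conjugation invariant measure
\[\sigma_\rr(z)=\bigotimes_c\ \sum_{|\la|=r_c}q^{\frac12e_c\ang{\la,\la}}z^{e_cn(\la')+(1-g_c)r_c}\,\sS^c_\la(z)\bigotimes_{b\in Z\cap C_c}\mu_{\la,b}.\]
Call a sequence of classes $(\rr_i,d_i)_{1\le i\le k}$ of nonzero ranks with sum $(\rr,d)$ \emph{admissible} if the sum of its first $j$ terms has slope $>\ta$ for $0<j<k$. Put
\begin{equation}\label{N}
\sN_w(\rr,d)=\sum_{\text{admissible}}(-1)^{k-1}\,[z_1^{d_1}\cdots z_k^{d_k}]\int\Lambda_w\ d\sigma_{\rr_1}(z_1)\cdots d\sigma_{\rr_k}(z_k).
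\end{equation}
This is a finite sum.

\begin{theorem}\label{main}
Suppose that some $e_c$ is positive and that \eqref{large} holds. Then $\sH_w(\rr,d)=\sN_w(\rr,d)$.
\end{theorem}

Thus, once the singularities, their incidence with the components, the genera and the degrees $l_c$ are fixed, the count is a Laurent polynomial in the Weil numbers of the $C_c$.
It does not see the position of the points that are glued.
For smooth $X$ we have $\Lambda_1=1$, and we recover the formula of \cite{MS}, with the power of $z$ corrected as in \cite{MO}.

For the usual Higgs sheaves, write $\sN^\ta_w(X;T)=1+\sum\sN_w(\rr,d)T^\rr$, summing over classes of slope $\ta$.

\begin{theorem}\label{canonical}
Let $X$ be Gorenstein and $L=\omega_X$. Suppose that $w(\cO_X)=1$ and $w(E\oplus\cO_X)=w(E)$.
If \eqref{large} holds, then $\sH_w(\rr,d)$ is the coefficient of $T^\rr$ in
\[\sN^\ta_w(X;T)\prod_{y}\sN^\ta_\bun\big(X\otimes\bk(y);T^{\deg y}\big),\]
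where $y$ runs over the closed points of $\mathbb G_m$.
\end{theorem}

For nodal curves we can evaluate \eqref{N} completely. Assume that the branches $b,b'$ of each node are rational.
Attach an alphabet $Y_b$ to each branch. Let $p_n$ denote the power sums and $\tilde H_\la$ the modified Macdonald polynomials, with $\tilde H_{(2)}[Y;z,q]=s_2+zs_{11}$.
Let $\al_{c,i}$, $q/\al_{c,i}$ be the Weil numbers of $C_c$, and let $a,l$ be the arm and leg of a box. Put
\begin{gather}
\Om^c_\la=\prod_{\square\in\la}\frac{\prod_{i=1}^{g_c}(z^{a+1}-\al_{c,i}q^l)(z^a-\al_{c,i}^{-1}q^{l+1})}{(z^{a+1}-q^l)(z^a-q^{l+1})},\notag\\
\Om=\prod_c\sum_\la T_c^{|\la|}\,\Om^c_\la\prod_{\square\in\la}(-z^aq^l)^{e_c}\prod_{b\in Z\cap C_c}\tilde H_\la[Y_b;z,q],\label{Omega}\\
D_n=n(q^n-1)\sum_{\text{nodes }(b,b')}\frac{\partial^2}{\partial p_n[Y_b]\,\partial p_n[Y_{b'}]}.\notag
\end{gather}
The Adams operations $\psi_m$ that define $\Exp$ and $\Log$ raise $q,z,\al_{c,i},T_c$ and the letters of $Y_b$ to the power $m$.
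Let $\ev_u$ be the substitution $p_n[Y_b]\mapsto-(-q^{1/2}u_b)^n$. Define
\begin{align}
\sum_\rr\sK_\rr T^\rr&=\lim_{z\to1}\,(1-z)\Log\Big(\exp\Big(\sum_n(1-z^n)D_n\Big)\Om\Big),\label{K}\\
\sF^\ta_u&=\ev_u\,\exp\Big(\sum_nD_n\Big)\Exp\Big(\sum_{\ta h\cdot\rr\in\bZ}\sK_\rr T^\rr\Big).\notag
\end{align}
The completed stalk of $E$ at a node is the sum of a free module and $\hat\cO_b^{\kappa_b}\oplus\hat\cO_{b'}^{\kappa_{b'}}$.
Write $\sH_u$ for $\sH_w$ with $w=\prod u_b^{\kappa_b}$. Then $u=0$ gives vector bundles and $u=1$ gives all torsion-free sheaves.

\begin{theorem}\label{nodal}
Let $X$ be nodal as above. The limit \eqref{K} exists, and for every $\ta\in\mathbb Q$
\[1+\sum_{d=\ta h\cdot\rr}(-q^{1/2})^{-e\cdot\rr}\,\sH_u(\rr,d)T^\rr=
\begin{cases}\sF^\ta_u&\text{if some }e_c>0,\\
\sF^\ta_u\cdot\Exp\big((q-1)\Log\sF^\ta_0\big)&\text{if }L=\omega_X.\end{cases}\]
\end{theorem}

\begin{corollary}
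In both cases $\sH_u(\rr,d)$ depends on $d$ and $h$ only through the set of $\rr'\le\rr$ with $\ta h\cdot\rr'\in\bZ$.
If $X$ is irreducible, it depends on $d$ only through $\gcd(r,d)$.
\end{corollary}

In contrast with the smooth case, passing to Donaldson--Thomas invariants does not remove the dependence on the gcd (Example \ref{cubic}).
One may hope that the coprime count is independent of the degree on every curve. This is false.

\begin{theorem}\label{counter}
Fix $l>20$. For every sufficiently large prime $q$ there is an integral curve $X$ over $\mathbb F_q$, obtained by identifying ten points of an elliptic curve, such that $\sH_1(5,1)\ne\sH_1(5,2)$ for all $L$ of degree $l$.
\end{theorem}

We do not evaluate the local integrals for singularities other than nodes, and we do not know whether the coprime count is independent of the degree for all planar singularities.

Theorem \ref{main} is proved in \S\S2--4, following the plan of \cite{MS}: truncate to positive bundles, apply Serre duality, and count nilpotent pairs.
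The use of Poisson summation and alternating sums over flags is in the spirit of Chaudouard's trace formula approach \cite{C1}.
The other theorems are proved in \S\S5--7.

\section{Twisted Higgs sheaves}
The volume of a groupoid is $\sum_x1/|\Aut x|$. Fix a nontrivial character $\eta$ of $(\bk,+)$.
Trivialize $L$ near the singular points of $X$. We use this trivialization and $\varpi$ whenever we restrict a twisted map to $Z$.

\subsection{Passing to the normalization}\label{normal}
The inclusions $\nu_*K_C\subset\omega_X\subset N$ show that $\cO_C(-Z)\subset\cO_X$, so $A$ is well defined.
The form $\res(ff')$ on $R$ is nondegenerate.
By Rosenlicht's description of $\omega_X$, we have $f\in A^\perp$ if and only if $f\varpi\in\omega_X$. Hence
\begin{equation}\label{Aperp}
A^\perp\subset A,\qquad\text{with equality if }N=\omega_X.
\end{equation}

Let $\cA$ be the category of triples $x=(F,\vt,V)$, where $F$ is a vector bundle on $C$, $\vt:F\to F\otimes\nu^*L$, and $V\subset F|_Z$ is a $\vt$-invariant $A$-submodule.
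A subobject is a $\vt$-invariant subbundle $F'$ equipped with $V\cap F'|_Z$; the quotient carries the image of $V$.
The functor $x\mapsto E(x)=\ker(\nu_*F\to F|_Z/V)$ is faithful and exact, and it identifies the subobjects of $x$ with the saturated Higgs subsheaves of $E(x)$.
We define the class, semistability and Harder--Narasimhan (HN) filtration of $x$ to be those of $E(x)$. In particular $d=\chi(F)-\dim F|_Z/V$.

The objects with $RV=F|_Z$ form a category equivalent to that of Higgs sheaves on $X$.
The inverse sends $E$ to $F=\nu^*E/\text{torsion}$ and $V=E/F(-Z)$. This description is classical, cf.\ \cite{Bh}.

\subsection{Homological properties}
A \emph{pair} $(M,V)$ is a finite projective $R$-module with an $A$-submodule; morphisms of pairs are $R$-linear maps respecting the submodules.
Write $\fg_V=\End(M,V)\subset\fg$.

\begin{lemma}\label{perp}
If $f\in\Hom_R(M,M')$ is orthogonal to all morphisms $(M',V')\to(M,V)$, then $f$ is a composite of morphisms $(M,V)\to(R^n,A^n)\to(M',V')$.
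In particular $f(V)\subset V'$, and $\fg_V^\perp$ is a two-sided ideal of $\fg_V$.
\end{lemma}
\begin{proof}
Composition with $\res$ identifies $\Hom_R(M,R)$ with the $\bk$-dual of $M$.
So $g:M'\to M$ is a morphism of pairs if and only if $\res\xi(gv')=0$ for all $v'\in V'$ and all $\xi:M\to R$ with $\res\xi(V)=0$.
Therefore $f$ is a sum of maps $m\mapsto\xi(m)v'$ with such $\xi$ and $v'$.
As $V$ is an $A$-module, $\xi(V)\subset A^\perp\subset A$.
\end{proof}

\begin{lemma}\label{ext}
Let $(F_i,\vt_i)$, $i=1,2$, be Higgs bundles on $C$ of ranks $\rr_i$, and let $\te_{12}:F_2|_Z\to F_1|_Z$.
Consider extensions $0\to F_1\to F\to F_2\to0$ of Higgs bundles, equipped with an $R$-linear splitting over $Z$ in which $\vt|_Z$ has off-diagonal block $\te_{12}$. Their volume is
\[q^{\sum l_cr_{1,c}r_{2,c}}\sum_\phi\eta\ang{\phi|_Z,\te_{12}},\]
where $\phi$ runs over the maps $F_1\to F_2\otimes\nu^*(NL^{-1})$ commuting with the Higgs fields.
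\end{lemma}
\begin{proof}
Put $\cK=\mathcal Hom(F_2,F_1)(-Z)$ and $\cK'=\cK\otimes\nu^*L$.
Extensions of bundles split over $Z$ are classified by $\xi\in H^1(\cK)$ and have automorphism group $H^0(\cK)$.
A Higgs field as required exists if and only if $\vt_1\xi-\xi\vt_2=\pm\partial\te_{12}$ in $H^1(\cK')$, where $\partial$ is the connecting map and the sign is a matter of convention.
The Higgs fields then form a torsor under $H^0(\cK')$.
By orthogonality of characters, the volume is $q^{\chi(\cK')-\chi(\cK)}\sum_\phi\eta(\phi(\partial\te_{12}))$, summed over the $\phi\in H^1(\cK')^*$ that kill all $\vt_1\xi-\xi\vt_2$.
Now apply Serre duality.
\end{proof}

\subsection{Hall algebras and the integration map}
Let $\cB$ be the category of triples $(M,\te,V)$, with $(M,V)$ a pair and $\te\in\fg_V$.
Subobjects are $\te$-invariant submodules of $M$ which are $R$-direct summands, with the induced $V$.
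The Hall algebras $\cH$ of $\cA$ and $\cH_Z$ of $\cB$ consist of finitely supported complex functions on isomorphism classes, with the product
$(f_1*f_2)(x)=\sum_{x'\subset x}f_1(x')f_2(x/x')$.
We also allow series whose components of each class are finitely supported and have slopes bounded below.

For $f\in\cH_Z$ and $\Phi\in\fg$ put $\hat f(M,V;\Phi)=\sum_{\te\in\fg_V}f(M,\te,V)\eta\ang{\Phi,\te}$.
Let $\cJ$ consist of the $f$ such that $\hat f(M,V;\Phi)=0$ for all pairs $(M,V)$ and all $\Phi\in\fg_V$.

\begin{lemma}
$\cJ$ is a two-sided ideal of $\cH_Z$.
\end{lemma}
\begin{proof}
Let $\Phi\in\fg_V$. Fix a direct summand $M_1\subset M$ with quotient $M_2$. Let $\fp\subset\fg$ be its stabilizer and $\fn=\Hom_R(M_2,M_1)=\fp^\perp$.
By Fourier inversion on $\End_RM_i$, the contribution of $M_1$ to $\widehat{f_1*f_2}(M,V;\Phi)$ is proportional to
\[\sum_{\Phi_1,\Phi_2}\hat f_1(M_1,V_1;\Phi_1)\hat f_2(M_2,V_2;\Phi_2)\sum_{\te\in\fp_V}\eta\ang{\Phi-\tilde\Phi,\te},\]
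where $\tilde\Phi\in\fp$ is any lift of $(\Phi_1,\Phi_2)$.
The inner sum vanishes unless $\Phi-\tilde\Phi\in\fp_V^\perp=\fn+\fg_V^\perp$.
In that case we can choose the lift in $\Phi+\fg_V^\perp$, which lies in $\fg_V$ by Lemma \ref{perp}.
Then $\Phi_i\in\fg_{V_i}$ for $i=1,2$. So every term vanishes if $f_1$ or $f_2$ is in $\cJ$.
\end{proof}

Define $I:\cH\to(\cH_Z/\cJ)[T,z^{\pm1}]$ as follows. For $f$ supported in class $(\rr,d)$ put
\[I(f)(\beta)=q^{-\frac12\sum l_cr_c^2}\,T^\rr z^d\sum_{(x,\ \iota:\,x|_Z\simeq\beta)}\frac{f(x)}{|\Aut(x,\iota)|},\qquad\beta\in\cB.\]

\begin{proposition}\label{mult}
Suppose that every HN slope of an object in the support of $f_1$ exceeds every HN slope of an object in the support of $f_2$.
Then $I(f_1*f_2)=I(f_1)*I(f_2)$.
\end{proposition}
\begin{proof}
The value of $I(f_1*f_2)$ at $(M,\te,V)$ is a sum over subobjects $M_1\subset M$, over objects $x_1,x_2$ whose restrictions to $Z$ are identified with $M_1$ and $M_2=M/M_1$, and over extensions.
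Choose a complement to each $M_1$ and apply Lemma \ref{ext}. The terms with $\phi=0$ give $I(f_1)*I(f_2)$.

We claim that the other terms add up to an element of $\cJ$.
Multiply them by $\eta\ang{\Phi,\te}$ with $\Phi\in\fg_V$ and sum over $\te$, keeping $M_1,x_1,x_2$, the identifications and $\phi$ fixed.
Then $\te$ runs over the empty set or over a coset of $\Hom((M_2,V_2),(M_1,V_1))$.
The sum vanishes unless $\phi|_Z+\Phi_{21}$ is orthogonal to this group, where $\Phi_{21}:M_1\to M_2$ is induced by $\Phi$.
Since $\Phi_{21}(V_1)\subset V_2$, Lemma \ref{perp} then gives $\phi(V_1)\subset V_2$.
So $\phi$ defines a map of Higgs sheaves $E(x_1)\to E(x_2)\otimes NL^{-1}$ on $X$.
Its image $E'$ is a quotient of $E(x_1)$, and $E'\otimes LN^{-1}$ embeds in $E(x_2)$.
As $\chi(E'\otimes LN^{-1})=\chi(E')+e\cdot\rk E'\ge\chi(E')$, the hypothesis forces $E'=0$. Thus $\phi=0$.
\end{proof}

\subsection{Invariants}
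The functional $\ell_w(f)=\sum_{\beta=(M,\te,V)}w(V)f(\beta)/|\Aut\beta|$ is a combination of the values $\hat f(M,V;0)$, so it vanishes on $\cJ$.
If $\one^{\rm ss}_{\rr,d}$ is the indicator function of the semistable objects of class $(\rr,d)$, then \S\ref{normal} gives
\begin{equation}\label{inv}
\ell_wI(\one^{\rm ss}_{\rr,d})=\sH_w(\rr,d)T^\rr z^d.
\end{equation}

\section{Positive Higgs sheaves}
A bundle $F$ on $C$ is \emph{positive} if on each component its HN factors have degree $\ge0$.
An object $(F,\vt,V)$ is positive if $F$ is. This property passes to quotients and extensions.
There are finitely many positive objects in each class, and their slopes are bounded below.

\begin{lemma}\label{pos}
Assume \eqref{large}. An object of rank $\le\rr$ whose HN slopes are $\ge\ta$ is positive.
\end{lemma}
\begin{proof}
Suppose that the bundle $F|_{C_c}$ has HN slopes $a_1<a_2<\cdots$ with $a_1<0$.
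Let $j$ be the first index with $a_{j+1}-a_j>|l_c|$, or the last index if there is no such gap.
Let $F''$ be the quotient of $F$, supported on $C_c$, with slopes $a_1,\dots,a_j$.
Its kernel has no nonzero map to $F''\otimes\nu^*L$, so $F''$ defines a quotient object.
This object has slope at most $\chi(F'')/(h_c\rk F'')<1+r_c|l_c|$, a contradiction.
\end{proof}

The next lemma is a form of Reineke's solution of the HN recursion \cite{R}.

\begin{lemma}\label{factor}
Let $a=1+\sum a_\gamma$ be a series in an algebra graded by classes, where $\gamma$ has nonzero rank and slope bounded below.
There is a unique factorization $a=a^>a^0a^<$ into series with constant term $1$ whose other terms have slopes $>\ta$, $=\ta$, $<\ta$ respectively.
For $\gamma$ of slope $\ta$ we have $a^0_\gamma=\sum(-1)^{k-1}a_{\gamma_1}\cdots a_{\gamma_k}$, summed over admissible sequences with sum $\gamma$.
\end{lemma}
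\begin{proof}
Existence and uniqueness follow by induction on the rank.
Put $b=(a^>)^{-1}$. Taking the parts of slope $>\ta$ and $=\ta$ in $ba=a^0a^<$ gives $b=1-[b(a-1)]_{>\ta}$ and $a^0=1+[b(a-1)]_\ta$.
Iterate the first identity and substitute into the second.
\end{proof}

Define a conjugation invariant measure $\tilde\sigma_\rr$ by its values on class functions:
\begin{equation}\label{tsigma}
\int f\,d\tilde\sigma_\rr=q^{\frac12\sum e_cr_c^2}\sum_{(F,\phi)}\frac{f(\phi|_Z)\,z^{\chi(F)}}{|\Aut(F,\phi)|}.
\end{equation}
Here $F$ is positive of rank $\rr$ and $\phi:F\to F\otimes\nu^*(NL^{-1})$ is arbitrary.

\begin{theorem}\label{reduction}
Assume \eqref{large}. Then $\sH_w(\rr,d)$ is given by the right side of \eqref{N} with $\tilde\sigma$ in place of $\sigma$.
\end{theorem}
\begin{proof}
Work in ranks $\le\rr$. Let $\one^+$ be the indicator function of positive objects.
By Lemma \ref{pos} and the HN filtration, $\one^+=\one^>*\one^0*\one^<$.
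The factors are the indicator functions of the objects with all HN slopes $>\ta$, of those with all HN slopes $=\ta$, and of the positive objects with all HN slopes $<\ta$.
By Proposition \ref{mult}, $I$ turns this into the factorization of $a=I(\one^+)$ from Lemma \ref{factor}.
In view of \eqref{inv}, it remains to compute $\ell_w(a_{\gamma_1}*\dots*a_{\gamma_k})$.

By Serre duality, the number of Higgs fields on $F$ with restriction $\te$ to $Z$ is
\[q^{\chi(\mathcal End(F)\otimes\nu^*L(-Z))}\sum_{\phi:F\to F\otimes\nu^*(NL^{-1})}\eta\ang{\phi|_Z,\te}.\]
The exponent equals $\frac12\sum_c(l_c+e_c-\deg Z|_{C_c})r_c^2$. So the rank $\rr$ part of $a$ is the function
\[(M,\te,V)\mapsto T^\rr z^{-\dim M/V}\,|\GL(M)|\,|\fg|^{-1/2}\int\eta\ang{\Phi,\te}\,d\tilde\sigma_\rr(\Phi).\]
Let $\fp\subset\fg$ be the stabilizer of the flag $M^\bullet$ and let $\fn=\fp^\perp$ consist of the elements acting by zero on all $M_i$.
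For functions $f_i$ supported in rank $\rr_i$ we have
\[\ell_w(f_1*\dots*f_k)=\frac1{|\fn|\prod|\GL(M_i)|}\sum_Vw(V)\sum_{\te\in\fp_V}\prod_if_i(M_i,\te_i,V_i).\]
Substitute the previous formula and sum over $\te$. Since $|\fn|^2\prod|\End_RM_i|=|\fg|$, we obtain the integral of \eqref{Lambda}.
\end{proof}

\section{Counting nilpotent pairs}
\begin{lemma}\label{nilp}
Suppose that some $e_c$ is positive. If $(F_i,\phi_i)$ are pairs as in \eqref{tsigma} and $(\phi_i|_Z)_i\perp\fp_V$ for some $V$, then all $\phi_i$ are nilpotent.
\end{lemma}
\begin{proof}
As $\fp_V^\perp=\fn+\fg_V^\perp$, there is $\Psi\in\fp\cap\fg_V^\perp$ with graded pieces $\phi_i|_Z$.
By Lemma \ref{perp}, $\Psi=fg$ factors through $(R^n,A^n)$. Hence $\det(1-t\Psi)=\det(1-tgf)\in A[t]$.
So the coefficient of $t^j$ in $\prod_i\det(1-t\phi_i)$ descends to a section of $(NL^{-1})^j$ on $X$.
For $j>0$ this line bundle has degree $\le0$ on every component and $<0$ on one. Since $X$ is connected, the section is zero.
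\end{proof}

For the moment let $C$ be a single component. The result of Schiffmann that we need is
\begin{equation}\label{Sch}
\sum_{(F,\phi)}\frac{z^{\deg F}}{|\Aut(F,\phi)|}=\sS_\la(z),
\end{equation}
where $F$ is positive and $\phi\in\End F$ is nilpotent with generic Jordan blocks of sizes $\la_i$; see \cite[\S5]{S}, \cite[\S5]{MS}.
We refine it by a condition along $Z$. For reduced $Z$ and no twist such a factorization is due to Mellit \cite{M2}; related Euler products over number fields appear in \cite{C2}.

\begin{proposition}\label{euler}
Let $D$ be a divisor of degree $e\ge0$ disjoint from $Z$, and let $f_b$, $b\in Z$, be class functions on $\mathfrak{gl}_r(R_b)$.
Summing over positive $F$ of rank $r$ and nilpotent $\phi:F\to F(-D)$ of generic type $\la$, we have
\[\sum_{(F,\phi)}\frac{z^{\deg F}\prod_bf_b(\phi)}{|\Aut(F,\phi)|}
=q^{\frac e2(\ang{\la,\la}-r^2)}z^{en(\la')}\,\sS_\la(z)\prod_b\int f_b\,d\mu_{\la,b}.\]
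\end{proposition}
\begin{proof}
Let $Q\subset\GL_r$ be the parabolic subgroup with nilradical $\fu=\fu_\la$, and let $\fu^\circ\subset\fu$ be the open set where all $U_i$ are surjective.
Over a field or a local ring, any basis of the top quotient adapted to the kernels of the maps $U_i\cdots U_1$ lifts to generators of a Jordan basis for $U\in\fu^\circ$.
Hence $\fu^\circ$ is a single $Q$-orbit over such rings. Fix $U^0\in\fu^\circ(\bk)$.
For the same reason its centralizer $H\subset Q$ maps onto a parabolic subgroup of the first diagonal block.
Like all centralizers in $\GL_r$, the group $H$ is unimodular.

Let $K$ be the function field and $\bA\supset\bO$ the adeles and integral adeles. By the Iwasawa decomposition our groupoid is
\[H(K)\backslash\{g\in Q(\bA):\ U:=g^{-1}U^0g\in\fu(\bO(-D))\}/Q(\bO),\qquad F_g=g\bO^r.\]
If $G_1,G_2,\dots$ are the graded pieces of $F_g$, with $G_1$ the top quotient, then $\phi$ gives generically surjective maps $G_i(D)\to G_{i+1}$.
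So $F_g$ is positive if and only if $G_1$ is.

A double coset $H(\bA)gQ(\bO)$ amounts to a $Q(\hat\cO_x)$-orbit $o_x\subset\fu^\circ(K_x)$ for each place $x$, with $o_x=\fu^\circ(\hat\cO_x)$ for almost all $x$.
By the Iwasawa decomposition in the first block, we may choose $g$ with first diagonal block $1$.
Extend $\delta$ to $\fu^\circ(K_x)$ as $\deg x$ times the sum over $i$ of the least valuation of a maximal minor of $U_i\cdots U_1$.
Since $U_i\cdots U_1=g_{i+1}^{-1}U^0_i\cdots U^0_1$, we have $\deg F_g=\sum_x\delta(U_x)$.
For $h\in H(\bA)$ we have $\deg F_{hg}=\deg F_h+\deg F_g$, and $F_{hg}$ has the same top quotient as $F_h$.
So the double coset contributes
\[\Theta(z)\prod_x\frac{f_x(U_x)z^{\delta(U_x)}}{\vol\big(H(K_x)\cap g_xQ(\hat\cO_x)g_x^{-1}\big)},\qquad
\Theta(z)=\int_{H(K)\backslash H(\bA),\ G_1\text{ positive}}z^{\deg F_h}dh.\]
Here $\vol H(\hat\cO_x)=1$, and $f_x=1$ for $x\notin Z$.

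The inverse of the local volume is the measure of $o_x\subset\fu^\circ(K_x)=H(K_x)\backslash Q(K_x)$ for the quotient of the left Haar measures.
Under $Q(K_x)$ this quotient measure transforms by the same modulus character as $dU$, so the two are proportional.
Normalize $dU$ to give $\fu^\circ(\hat\cO_x)$ measure $1$. Our sum becomes the $z$-adically convergent product
\[\Theta(z)\prod_x\int_{\fu(\hat\cO_x(-D))}f_x(U)z^{\delta(U)}dU.\]
Multiplying $U$ by a uniformizer multiplies $dU$ by $q^{-\deg x\dim\fu}$ and adds $n(\la')\deg x$ to $\delta$.
Also $\dim\fu=(r^2-\ang{\la,\la})/2$. Compare with the case $D=0$, $f=1$, which is \eqref{Sch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an isomorphism $\nu^*(NL^{-1})\simeq\cO_C(-D)$ compatible with the trivialization along $Z$.
Proposition \ref{euler} says that $\sigma_\rr$ is the part of \eqref{tsigma} with $\phi$ nilpotent; this holds whenever all $e_c\ge0$.
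Apply Theorem \ref{reduction} and Lemma \ref{nilp}.
\end{proof}

\section{The canonical twist}
\begin{proof}[Proof of Theorem \ref{canonical}]
Consider the groupoid whose objects consist of a pair $(M,V)$, a flag $M^\bullet$ of direct summands, an element $\Psi\in\fp\cap\fg_V^\perp$, positive bundles $F_i$ with endomorphisms $\phi_i$, and isomorphisms $(F_i,\phi_i)|_Z\simeq(M_i,\Psi_i)$.
The $i$-th step has class $\gamma_i=(\rk F_i,\chi(F_i)-\dim M_i/V_i)$.
Let $G(\gamma_1,\dots,\gamma_k)$ be its volume with the weight
$w(V)|\fg_V/\fg_V^\perp|^{1/2}=w(V)|\fg_V||\fg|^{-1/2}$. Zero steps are allowed and do not change $G$.

The number of $\Psi$ with given graded pieces $\Phi$ is $|\fn\cap\fg_V^\perp|=|\fn||\fp_V|/|\fg_V|$ if $\Phi\perp\fp_V$, and zero otherwise.
The flag has $|\fn|\prod|\GL(M_i)|$ automorphisms.
So $G(\gamma_1,\dots,\gamma_k)$ is the coefficient appearing in Theorem \ref{reduction}.

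Since $\Psi\in\fg_V$, the tuple $(\Psi,\phi_i)$ is an endomorphism of the whole object.
It splits the object canonically into primary parts indexed by the closed points $y\in\bA^1$.
For $y\ne0$ the projector is a polynomial in $\Psi$ without constant term, so it lies in the ideal $\fg_V^\perp$.
Hence $\fg_V/\fg_V^\perp$ depends only on the part at $y=0$.
Moreover, by Lemma \ref{perp}, the pair at $y\ne0$ is a retract of $(R^n,A^n)$, that is, the local type of a vector bundle. So $w$ also depends only on the part at $0$.
Conversely $\fg_V^\perp=\fg_V$ for such local types, by \eqref{Aperp}.
The semisimple part of the endomorphism identifies $y$-primary objects with nilpotent objects of vector bundle type on $X\otimes\bk(y)$, dividing classes by $\deg y$.
Writing $G_y$ for the volumes of $y$-primary objects, we get
\[G(\gamma_1,\dots,\gamma_k)=\sum_{\gamma_i=\sum_y\gamma_{i,y}}\prod_yG_y(\gamma_{1,y},\dots,\gamma_{k,y}).\]

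Regard $G$ and $G_y$ as functionals on the free algebra with generators $a_\gamma$, where $\gamma$ runs over the classes of slope at least some lower bound valid for all positive objects.
Give it the coproduct for which $a=1+\sum a_\gamma$ is group-like.
The last formula says that $G$ is the convolution of the $G_y$.
Uniqueness in Lemma \ref{factor}, applied to $a\otimes a$, shows that $a^0$ is group-like.
Recording ranks by $T$, we obtain $G(a^0)=\prod_yG_y(a^0)$.
By Proposition \ref{euler} the factors are the series in the theorem, and by Theorem \ref{reduction} the coefficient of $T^\rr$ on the left is $\sH_w(\rr,d)$.
\end{proof}

\section{Nodal curves}
\subsection{Symmetric functions}\label{sym}
For a nilpotent endomorphism $\Phi$ of $\bk^n$, let $\sP_\Phi[Y]$ be the generating function of $\Phi$-invariant flags by the dimensions of their steps.
If $\Phi$ has Jordan type $\mu$, this is the modified Hall--Littlewood function $\sP_\mu=\sum_\la q^{n(\mu)}K_{\la\mu}(q^{-1})s_\la$.
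These functions form a basis of the symmetric functions and have the following properties; see \cite[Ch.~III]{Mac} and \cite[\S2]{M2}.
\begin{enumerate}
\item[(a)] $\sP_\Phi[Y+Y']=\sum_W\sP_{\Phi|W}[Y]\,\sP_{\Phi|(\bk^n/W)}[Y']$, over invariant subspaces $W$.
\item[(b)] The number of isomorphisms $\Phi\simeq\Phi'$ is the constant term of
\[\exp\Big(\sum_mm(q^m-1)\frac{\partial^2}{\partial p_m[Y]\,\partial p_m[Y']}\Big)\sP_\Phi[Y]\,\sP_{\Phi'}[Y'].\]
\item[(c)] $\ev_u\sP_\Phi$ is $q^{n^2/2}u^n$ if $\Phi=0$, and zero otherwise. (In degree $n$, $\ev_u$ is $(q^{1/2}u)^n$ times the coefficient of $s_{1^n}$.)
\end{enumerate}

We use two theorems of Mellit, for $Z$ reduced with rational points.
The first \cite[\S5]{M2} states that inserting $\prod_b\sP_{\phi(b)}[Y_b]$ in \eqref{Sch} multiplies the result by $\prod_b\tilde H_\la[Y_b;z,q]$.
(He works with dual bundles and conjugate partitions.)
Let $\Om^+$ be the series \eqref{Omega} with $z^{(1-g_c)|\la|}\sS^c_\la$ in place of $\Om^c_\la$. By Proposition \ref{euler} and $\ang{\la,\la}=2n(\la)+|\la|$,
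\begin{equation}\label{plus}
\Om^+=\sum_\rr(-q^{1/2})^{-e\cdot\rr}\,T^\rr\int\prod_b\sP_{\Phi_b}[Y_b]\,d\sigma_\rr.
\end{equation}
For the second, treat $q$ and the Weil numbers as variables and write
\[\Log\Om^+=\sum_{c,r,d}\sA_{c,r,d}T_c^rz^d,\qquad\Log\Om=\sum_{c,r}\frac{\sB_{c,r}(z)}{1-z}T_c^r.\]
Then \cite[Theorems 7.1, 7.2]{M2} give
\begin{equation}\label{stable}
\sB_{c,r}(z)\text{ is polynomial in }z,\qquad\sA_{c,r,d}=\sB_{c,r}(1)\ \text{ for }d\gg0.
\end{equation}
This is stated there for $e_c=0$ and any number of alphabets.
The general case follows by adding $e_c$ alphabets and evaluating them plethystically at $-1$, because $\tilde H_\la[-1;z,q]=\prod_\square(-z^aq^l)$.

\subsection{The local factor}
Let $D^{ij}_n$ be the operator $D_n$ on a tensor product, with the derivatives in $Y_b$ acting on the $i$-th factor and those in $Y_{b'}$ on the $j$-th.

\begin{proposition}\label{node}
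For nilpotent $\Phi$ and $w=\prod u_b^{\kappa_b}$ we have
\[\Lambda_w(\Phi)=\ev_u^{\otimes k}\exp\Big(\sum_{n,i,j}z_{\min(i,j)}^{-n}D_n^{ij}\Big)\bigotimes_{i=1}^k\prod_b\sP_{\Phi_{i,b}}[Y_b].\]
\end{proposition}
\begin{proof}
Both sides are products over nodes, so consider one node. Then $M=M'\oplus M''$, and the form on $\fg$ is a multiple of the difference of the two trace forms.
A subspace $V$ with $RV=M$ is a fibre product $M'\times_WM''$ of two surjections onto $W\simeq M/V$, with kernels $K',K''$.
Split the two flags induced on $W$ simultaneously and lift the splitting. We get
\[M'=\bigoplus_iK'_i\oplus\bigoplus_{i,j}W_{ij},\qquad M''=\bigoplus_jK''_j\oplus\bigoplus_{i,j}W_{ij},\]
with the flags given by $i\le m$ in $M'$ and by $j\le m$ in $M''$.
So the dimensions $\kappa'_i,\kappa''_j,n_{ij}$ of the summands determine the $\fp^\times$-orbit of $V$.
The image of $M^m$ in $W$ is the sum of the $W_{ij}$ with $\min(i,j)\le m$. Hence the monomial in \eqref{Lambda} is $\prod z_{\min(i,j)}^{-n_{ij}}$.

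The subspace $V$ canonically induces a flag on $M'_i$ with steps $K'_i,W_{i1},\dots,W_{ik}$, a flag on $M''_j$ with steps $K''_j,W_{1j},\dots,W_{kj}$, and an identification of the two copies of each $W_{ij}$.
Call this datum $\xi$, and let $\fm_\xi\subset\fm=\prod\End_RM_i$ be the subalgebra preserving it.
Every such datum occurs, and the splitting shows that $\fp_V\to\fm_\xi$ is onto.
Its kernel is nilpotent, so it is also onto on units.
Therefore the $V$ inducing $\xi$ form one orbit of $1+\fn$, and the sum of $|\fp_V|$ over them is $|\fn||\fm_\xi|$.
Counting dimensions gives $2\dim\fm_\xi=\dim\fm+\sum(\kappa'_i)^2+\sum(\kappa''_j)^2$. Thus
\[\Lambda_w(\Phi)=\sum_{\xi:\ \Phi\perp\fm_\xi}\prod_iq^{(\kappa'_i)^2/2}u_b^{\kappa'_i}\prod_jq^{(\kappa''_j)^2/2}u_{b'}^{\kappa''_j}\prod_{i,j}z_{\min(i,j)}^{-n_{ij}}.\]
The condition $\Phi\perp\fm_\xi$ says that $\Phi$ preserves the flags, vanishes on $K'_i$ and $K''_j$, and agrees on the two copies of $W_{ij}$.
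Properties (a), (b), (c) now give the formula.
\end{proof}

\subsection{Summing over graphs}
\begin{proof}[Proof of Theorem \ref{nodal}]
Both sides are periodic in $\ta$, so we may bound the rank and take $\ta\gg0$. We show that, whenever all $e_c\ge0$,
\begin{equation}\label{goal}
1+\sum_{d=\ta h\cdot\rr}(-q^{1/2})^{-e\cdot\rr}\sN_w(\rr,d)T^\rr=\sF^\ta_u.
\end{equation}
The theorem then follows from Theorems \ref{main} and \ref{canonical}, since $\prod_y\psi_{\deg y}(\sF)=\Exp((q-1)\Log\sF)$ for the product over closed points of $\mathbb G_m$.

\emph{Step 1: graphs.}
Insert Proposition \ref{node} and \eqref{plus} in \eqref{N}, write
$\Om^+=\exp\sum\frac1m\psi_m(\sA_{c,r,d}T_c^rz^d)$, and expand all exponentials using the Leibniz rule.
We obtain a sum over directed graphs $\Gamma$ with $s$ numbered vertices and $t$ numbered edges.
A vertex $v$ has labels $(c_v,r_v,m_v)$ and an edge $\eps$ has a label $n_\eps\ge1$.
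We also sum over degrees $d_v\in m_v\bZ$ and over ordered partitions of the vertices into $k$ nonempty blocks.
The summand is $(-1)^{k-1}\ev_u$ of
\begin{equation}\label{wt}
\frac1{s!\,t!}\prod_{\eps:v\to v'}D^{vv'}_{n_\eps}\ \bigotimes_v\frac1{m_v}\psi_{m_v}\big(\sA_{c_v,r_v,d_v/m_v}T_{c_v}^{r_v}\big),
\end{equation}
where the tensor factors are multiplied together at the end. It vanishes unless $m_v\mid n_\eps$ whenever $\eps$ meets $v$.
Put $h_v=h_{c_v}m_vr_v$ and, for a set $S$ of vertices,
\[f(S)=\sum_{v\in S}(d_v-\ta h_v)-\sum_{\eps\text{ meets }S}n_\eps.\]
The conditions in \eqref{N} say that $f$ vanishes on the set of all vertices and is positive on the union of the first $j$ blocks for $0<j<k$.

\emph{Step 2: the sum over blocks.}
The signed number of such partitions is $1$ minus the Euler characteristic of the poset $\{S:f(S)>0\}$.
Suppose that this poset is nonempty, and let $S_0$ maximize $f$. The function $f$ is supermodular, so
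\[f(S\cup S_0)\ge f(S)+f(S_0)-f(S\cap S_0)\ge f(S).\]
The inclusions $S\subset S\cup S_0\supset S_0$ therefore contract the poset, and the signed number is $0$.
So only degrees with $f\le0$ contribute, each once.
These inequalities say that $(d_v-\ta h_v)_v$ lies in the zonotope
\[\Pi_\Gamma=\sum_{\eps:v\to v'}[\,n_\eps\mathbf e_v,\ n_\eps\mathbf e_{v'}\,]\subset\mathbb R^s.\]
In particular $d_v\ge\ta h_v$, so by \eqref{stable} we may replace $\sA$ by $\sB(1)$ in \eqref{wt}.
Call the result $\wt(\Gamma)$; it does not depend on the $d_v$.
Put $\Xi=\prod m_v\bZ$. The left side of \eqref{goal} is the sum over $\Gamma$ of $\ev_u\wt(\Gamma)$ times the number of points of $\Xi-\ta(h_v)_v$ in $\Pi_\Gamma$.

\emph{Step 3: lattice points.}
This count resembles the count of semistable multidegrees in \cite{OS}.
We use Shephard's decomposition of a zonotope \cite[Ch.~9]{BR}.
It writes $\Pi_\Gamma$ as a disjoint union of half-open parallelepipeds, one for each spanning forest of $\Gamma$.
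Each is spanned by the vectors $\pm n_\eps(\mathbf e_v-\mathbf e_{v'})$ of the edges of the forest and has its vertices in $\Xi$.
For a tree $\mathsf t$ of the forest let $m_{\mathsf t}=\gcd_{v\in\mathsf t}m_v$.
The affine span of the parallelepiped meets $\Xi-\ta(h_v)_v$ if and only if
\begin{equation}\label{div}
\ta\sum_{v\in\mathsf t}h_v\in m_{\mathsf t}\bZ\qquad\text{for every }\mathsf t.
\end{equation}
In that case the number of points is the index of the lattice spanned by the edge vectors in the intersection of its real span with $\Xi$. This index is
\[\prod_{\mathsf t}i(\mathsf t),\qquad i(\mathsf t)=m_{\mathsf t}\,\frac{\prod_{\eps\in\mathsf t}n_\eps}{\prod_{v\in\mathsf t}m_v}.\]

\emph{Step 4: resummation.}
We now sum over graphs with a chosen spanning forest. The edges outside the forest are arbitrary and produce the operator $\exp\sum D_n$.
The forests produce the exponential of $\sum\wt(\mathsf t)i(\mathsf t)$, summed over trees satisfying \eqref{div}.
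Let $\cT_m$ be this sum over all trees with $m_{\mathsf t}=m$, without condition \eqref{div}.
Multiplying all $m_v$ and $n_\eps$ by $m$ preserves $i(\mathsf t)$ and \eqref{div}.
It replaces $\wt(\mathsf t)$ by $\frac1m\psi_m\wt(\mathsf t)$, because a tree has one more vertex than it has edges.
Hence $\cT_m=\frac1m\psi_m\cT_1$, and the forests produce $\Exp$ of the part of $\cT_1$ with $\ta h\cdot\rr\in\bZ$.

It remains to identify $\cT_1$ with \eqref{K}.
The same expansion writes $\log(\exp(\sum(1-z^n)D_n)\Om)$ as a sum over connected graphs.
The weight is $\wt(\Gamma)$ with $\sB(z)$ in place of $\sB(1)$, multiplied by $\prod_\eps(1-z^{n_\eps})/\prod_v(1-z^{m_v})$.
Only trees have a pole at $z=1$, and it is simple.
So $(1-z)\log$ tends to $\sum_m\frac1m\cT_m=\sum_mm^{-2}\psi_m\cT_1$.
Consequently $(1-z)\Log$ tends to $\sum_{j,m}\mu(j)(jm)^{-2}\psi_{jm}\cT_1=\cT_1$.
\end{proof}

\begin{example}\label{cubic}
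Let $X$ be the split nodal cubic, with alphabets $Y,Y'$.
If $\deg L=1$, then $(q-1)\sK_2=s_{11}[Y]s_{11}[Y']+p_1[Y]p_1[Y']$.
So there are $q^3(q^2-1)$ stable Higgs bundles of rank two and given odd degree.

If $L=\omega_X$, then $\Om=\Exp\big(Tp_1[Y]p_1[Y']/((q-1)(1-z))\big)$ by the Cauchy identity.
The only trees that contribute are directed paths, so $\sK_r=p_1[Y]p_1[Y']/(q-1)$ for all $r$, and
\[\sF^0_0=\prod_{n\ge1}\frac{1-T^n}{1-2T^n}.\]
Define the Donaldson--Thomas invariants of Higgs bundles as in \cite{MS}, by applying $(q-1)\Log$ to the series of a given slope.
In rank two they equal $2q(q-1)$ in even degree and $q(q-1)$ in odd degree.
\end{example}

\section{Dependence on the degree}
\begin{proof}[Proof of Theorem \ref{counter}]
Let $C$ be an elliptic curve with Weil numbers $\al,q/\al$, and let $Z_0$ be a sum of ten distinct rational points; these exist for large $q$.
Identify them to one point with local ring $\bk+\cO_C(-Z_0)$. We may take $Z=2Z_0$, so that $e=l-20>0$. Let $w=1$ and $h=1$.

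If $RV=M$, then $V\supset M(-Z_0)$. So $\fp_V\supset\fp(-Z_0)$, and only maps $\phi_i$ vanishing along $Z_0$ contribute in Theorem \ref{reduction}.
Reducing $M$ modulo $Z_0$ divides $|\fp_V||\fg|^{-1/2}$ by $\prod q^{10r_i^2/2}$.
By Proposition \ref{euler}, $\sH_1(5,d)$ is thus given, for $d\gg0$, by \eqref{N} with $(Z_0,e+10)$ in place of $(Z,e)$.
Now $V$ runs over the subspaces of $(\bk^5)^{10}$ that surject onto each factor.
The form on $\fg$ is a combination of the ten trace forms with nonzero coefficients.
We may take these coefficients to be $1$, since scaling preserves nilpotent classes.

Let $\Om^+_{r,d}$ be the coefficient of $T^rz^d$ in the series $\Om^+$ of \S\ref{sym} for $(C,Z_0,e+10)$.
By \eqref{plus}, each term of \eqref{N} is a finite sum of multilinear expressions in $\Om^+_{r_1,d'_1},\dots,\Om^+_{r_k,d'_k}$, with coefficients independent of $C$.
By \cite[\S\S3, 4.1]{M1}, $\sS_\la$ is a Laurent polynomial in $\al$ and equals $\Om_\la f_\la$.
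The only factors involving $\al$ in the denominator of $f_\la$ are $1-t_i/\al$ and $1-qt_i/(\al t_j)$, where $i\ne j$ and $t_i=q^{i-\la'_1}z^{\la_i}$ for $i\le\la'_1$.
They are nonzero at $\al=q$, whereas a corner box makes $\Om_\la$ vanish there.
So $\Om^+_{r,d}$ is divisible by $\al-q$ for $r>0$.

Fix $q$, regard $\al$ as a variable and work modulo $(\al-q)^2$.
Only the term $k=1$ survives, and $\Om^+-1\equiv\log\Om^+$. By \eqref{stable}, for $d\gg0$,
\[\Om^+_{5,d}\equiv\sB_5(1)\pm\one_{5\mid d}\,\frac{(1-\al^5)(1-q^5/\al^5)}{5(q^5-1)}\prod_bp_5[Y_b].\]
The fraction has a simple zero at $\al=q$.
Write $p_5=\sum\pi_\mu\sP_\mu$, and let $\hat\pi(\te)$ be the sum over $\mu$ of $\pi_\mu$ times the mean of $\eta(\Tr\Phi\te)$ over the nilpotent class $\mu$.
Then $\sH_1(5,d)$ is congruent to a term independent of $d$ plus a fixed nonzero multiple of $(\al-q)\Sigma_d$, where
\[\Sigma_d=\sum_{\operatorname{codim}V\equiv-d\ (5)}\ \sum_{\te\in\fg_V}\prod_b\hat\pi(\te_b).\]

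We estimate $\Sigma_d$ as $q\to\infty$. The function $\hat\pi$ is bounded, because $q^{-n(\mu)}\sP_\mu\to s_\mu$.
On scalars it equals $\sum\pi_\mu=p_5[1]=1$.
So the $\te$ that are scalar on $\bk^{50}$ contribute $q$ times the number of $V$.
This is asymptotic to $q^{1+24\cdot26}=q^{625}$ if $d\equiv1$, and to $q^{1+23\cdot27}=q^{622}$ if $d\equiv2$.

For any other $\te$, let $50-\rho$ be the largest dimension of an eigenspace over $\bar\bk$, so $\rho\ge1$.
There are $O(q^{1+10\rho})$ such $\te$, as the $5\times5$ matrices of rank $\rho_b$ form a variety of dimension $\le10\rho_b$.
The number of submodules of type $\kappa$ in a module of type $\mu$ over a discrete valuation ring is a polynomial in the size of the residue field, of degree $\sum\kappa'_i(\mu'_i-\kappa'_i)\le\frac14\sum(\mu'_i)^2$.
Hence $\te$ has $O(q^{50(50-\rho)/4})$ invariant subspaces.
These $\te$ contribute $O(q^{626-5\rho/2})=O(q^{624})$ in total. Thus $\Sigma_1\ne\Sigma_2$ for large $q$.

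It follows that $\sH_1(5,1)-\sH_1(5,2)$ is a nonzero Laurent polynomial in $\al$, of degree bounded independently of $q$.
By Deuring's theorem every integer of absolute value $\le2\sqrt q$ is the trace of Frobenius of an elliptic curve over the prime field $\mathbb F_q$.
For large $q$ one of these curves avoids the zeros of the polynomial.
\end{proof}

\end{document}
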